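\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\mc}{\mathcal}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Mad}{\textup{Mad}}
\newcommand{\SL}{\textup{SL}}

\begin{document}

\title[Multiplicatively badly approximable vectors]{On the Exact Dimension of Sets of Multiplicatively Badly Approximable Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

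\begin{abstract}
Write $\langle x\rangle$ for the distance from $x$ to the nearest integer. Extending a theorem of Badziahin, Fregoli and Kleinbock proved that $q(\log q)^{d-1}\log\log q\cdot\langle q\alpha_1\rangle\dotsm\langle q\alpha_d\rangle$ stays away from $0$ for a set of $\bs\alpha\in\R^d$ of full Hausdorff dimension. We remove the double logarithm and compute the dimension of the level sets: for all $d\ge2$ and all small $c\geq0$, the vectors with $\liminf q(\log q)^{d-1}\langle q\alpha_1\rangle\dotsm\langle q\alpha_d\rangle=c$ form a set of dimension exactly $d-\kappa_dc$, where $\kappa_d$ is explicit. More generally, the simultaneous and dual constants of all sub-vectors of length at least two can be given arbitrary small values, and the codimensions add up. The same formula holds inside products of missing-digit Cantor sets with a common base.
\end{abstract}

\maketitle

\section{Introduction}

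\subsection{The Main Result}

Let $d\ge2$. The Littlewood Conjecture predicts that
$$\liminf_{q\to\infty}q\langle q\alpha_1\rangle\dotsm\langle q\alpha_d\rangle=0$$
for every $\bs\alpha\in\R^d$. By \cite{EKL}, the exceptions form a set of Hausdorff dimension zero. It is natural to ask how large an extra factor $h(q)$ must be before exceptions become plentiful, that is, to study the sets
$$\Mad(d,h):=\Big\{\bs\alpha\in\R^d:\liminf_{q\to\infty}q\,h(q)\langle q\alpha_1\rangle\dotsm\langle q\alpha_d\rangle>0\Big\}.$$

By Gallagher's theorem \cite{Gal}, this set is Lebesgue-null for $h(q)=(\log q)^d$. For $d=2$, Bugeaud and Moshchevitin \cite{BM} showed that it nevertheless has full Hausdorff dimension, and Badziahin \cite{Bad} obtained the same conclusion for $h(q)=\log q\log\log q$. Fregoli and Kleinbock \cite[Theorem 1.1]{FK} proved it for every $d$, with $h(q)=(\log q)^{d-1}\log\log q$. Badziahin and Velani \cite[Conjecture L2]{BV} conjectured that $h(q)=\log q$ suffices when $d=2$.

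We show that $(\log q)^{d-1}$ suffices for every $d$, and that at this rate the dimension depends linearly on the approximation constant. Put
$$\lambda(\bs\alpha):=\liminf_{q\to\infty}q(\log q)^{d-1}\langle q\alpha_1\rangle\dotsm\langle q\alpha_d\rangle,\qquad
\kappa_l:=\frac{2^l}{\zeta(l+1)}\int\frac{dy_1\dotsm dy_{l-1}}{1+\max(y_1,\dots,y_l)},$$
where the integral is over the simplex $y_i\ge0$, $y_1+\dots+y_l=1$. For instance,
$$\kappa_2=\frac{8\log(4/3)}{\zeta(3)},\qquad\kappa_3=\frac{48\log(256/243)}{\zeta(4)}.$$

\begin{theorem}\label{thm:1}
For every $d\ge2$ there is $c_0>0$ such that, for all $0\le c<c_0$ and every box $B\subset\R^d$ with non-empty interior,
$$\dim_H\{\bs\alpha\in B:\lambda(\bs\alpha)=c\}=\dim_H\{\bs\alpha\in B:\lambda(\bs\alpha)\ge c\}=d-\kappa_dc.$$
\end{theorem}

For ordinary badly approximable matrices, Simmons \cite{Sim} found the corresponding codimension to first order as $c\to0$, extending results of Kurzweil and Hensley. In Theorem \ref{thm:1} there is no error term.

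\subsection{The Dual Case and Cantor Sets}

Badziahin, and Fregoli and Kleinbock, also treat linear forms, and \cite[Theorem 1.2]{FK} handles all sub-vectors of $\bs\alpha$ at once. For $S\subset\{1,\dots,d\}$ with $l=\#S\ge2$ we therefore define
\begin{align*}
\lambda_S(\bs\alpha)&:=\liminf_{q\to\infty}q(\log q)^{l-1}\prod_{i\in S}\langle q\alpha_i\rangle,\\
\lambda_S^*(\bs\alpha)&:=\liminf_{\bs q\in\Z^S,\ \|\bs q\|\to\infty}\Pi_+(\bs q)\big(\log\Pi_+(\bs q)\big)^{l-1}\Big\langle\sum_{i\in S}q_i\alpha_i\Big\rangle,
\end{align*}
where $\Pi_+(\bs q):=\prod_i\max(1,|q_i|)$. Fix an integer $b\ge2$ and sets $\mc D_1,\dots,\mc D_d\subset\{0,\dots,b-1\}$, each with at least two elements. Let $K$ be the set of $\bs\alpha\in[0,1]^d$ such that each $\alpha_i$ has a base $b$ expansion with digits in $\mc D_i$. Full digit sets give $K=[0,1]^d$.

\begin{theorem}\label{thm:2}
Let $d\ge2$. There is $c_0=c_0(K)>0$ with the following property. Choose any numbers $c_S,c_S^*\in[0,c_0)$, for all $S$ with $\#S\ge2$, and any open set $\mc O$ meeting $K$. Then the set
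$$\{\bs\alpha\in K\cap\mc O:\ \lambda_S(\bs\alpha)=c_S\text{ and }\lambda_S^*(\bs\alpha)=c_S^*\text{ for all }S\}$$
has Hausdorff and packing dimension equal to
$$\dim K-\sum_{\#S\ge2}\kappa_{\#S}\,(c_S+c_S^*).$$
The same is true if the conditions are replaced by $\lambda_S\ge c_S$ and $\lambda_S^*\ge c_S^*$.
\end{theorem}

Theorem \ref{thm:1} follows by periodicity, on taking all constants except $c_{\{1,\dots,d\}}$ to be zero.

\begin{rmk}
One would like to know the dimension for every $c$, and the obvious guess in Theorem \ref{thm:1} is $\max(0,d-\kappa_dc)$. We do not prove this. Our argument needs $c$ to be small compared with a rate of equidistribution, and for larger $c$ it gives only the upper bound implied by monotonicity. Note also that \cite[Theorem 1.2]{FK} includes a condition with $h=\log\log$ on the single coordinates $\alpha_i$, which we do not impose.
\end{rmk}

\subsection{Further Applications}

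The next statement is immediate from Theorem \ref{thm:2}.

\begin{cor}\label{cor}
The set of $\bs\alpha\in K$ for which all $\lambda_S(\bs\alpha)$ and $\lambda_S^*(\bs\alpha)$ are positive has Hausdorff dimension $\dim K$. If $h(q)=o((\log q)^{d-1})$, then $\dim_H(K\cap\Mad(d,h))<\dim K$.
\end{cor}

In particular, \cite[Conjecture L2]{BV} holds, and there are $\alpha,\beta$ in the middle-third Cantor set with $\liminf q\log q\langle q\alpha\rangle\langle q\beta\rangle>0$. Theorem \ref{thm:2} also shows that transference fails at this rate: each of $\lambda_S$, $\lambda_S^*$ can be positive while the other vanishes, on a set of full dimension.

Finally, inserting Corollary \ref{cor} in the estimate of Fregoli recalled in \cite[\S1.3]{FK}, one finds a full-dimensional set of $\bs\alpha\in K$ with
$$\sum_{q\le Q}\frac1{\langle q\alpha_1\rangle\dotsm\langle q\alpha_d\rangle}\ll_{\bs\alpha}Q(\log Q)^{2d-2}.$$
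For $d=2$ this matches the lower bound of L\^e and Vaaler \cite{LV}.

\section{Techniques and Overview of the Proof}

We use the notations $\ll$, $\asymp$ and $O(\cdot)$. The letters $C$ and $\eta$ denote large and small positive constants. Unless stated otherwise, constants may depend on $K$, and hence on $d$ and $b$.

As in \cite{FK}, the points to be removed form ``dangerous'' sets indexed by multi-times $\bs t$. We call them holes. With $t=\sum t_i$, a hole is essentially determined by the first $t+t_i$ digits of each coordinate $x_i$, and its measure is about $c\,t^{1-d}$. If the holes were independent, those determined by $m$ digits would leave a set of measure about $b^{-\kappa_dcm}$, which is what Theorem \ref{thm:1} asserts. Correlations of any fixed order are studied in \cite{BG,BFG}. Here we need independence conditionally on an event of exponentially small measure.

The proof rests on one observation. If holes are removed in a suitable order, then every earlier hole, except for a few neighbours, ignores the last digits of \emph{some} coordinate on which the new hole depends. The correlation with a product of such functions is measured by a cut norm, however many factors there are. This norm is bounded by the Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS} and Gowers \cite{Gow}, followed by effective equidistribution. The latter comes from B\'enard, He and Zhang \cite{BHZ}, and we reach general multi-times by moving in the central direction, as in \cite{KM12,AG}. The starting lattice is controlled because earlier holes have been avoided, an idea taken from \cite{FK}.

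In Section \ref{sec:count} we attach to each hole a weight $1+u$, in the manner of a Riesz product, such that all products of distinct functions $u$ are negligible. Holes near the walls of the cone of multi-times do not equidistribute, and for them we prove a one-sided estimate. Section \ref{sec:setup} shows that the product of the weights cannot concentrate where these estimates fail. In Section \ref{sec:proof} we conclude by an induction of the kind used in the Lov\'asz Local Lemma and by Peres and Schlag \cite{PS}.

\section{Digits, Cut Norms and Lattices}

\subsection{Digits}
We work on the space $\Sigma=\prod_i\mc D_i^{\N}$ of digit sequences with its uniform measure $\mu=\prod\mu_i$. We use the same letter for $x\in\Sigma$ and its image in $K$. If $z,z'$ are independent with law $\mu_i$, then
\begin{equation}\label{eq:frost}
\mathbb P(|z-z'|<1/T)\ll T^{-\eta},\qquad\int_{-T}^T|\hat\mu_i|^2\ll T^{1-\eta}\qquad(T\ge1).
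\end{equation}
The second bound follows from the first by means of the Fej\'er kernel.

A function or set is \emph{determined at} $\bs k\in\Z_{\ge0}^d$ if it depends only on the first $k_i$ digits of each $x_i$. The \emph{saturation at} $\bs k$ of a set is its smallest superset determined at $\bs k$. Let $\F^i_k$ be the $\sigma$-algebra generated by the first $k$ digits of $x_i$ and by all digits of the other coordinates. Let $E^i_k$ be the corresponding conditional expectation. For $\emptyset\neq I\subset\{1,\dots,d\}$ and $\bs m\in\Z_{\geq 0}^I$, put $E_{\bs m}:=\prod_{i\in I}E^i_{m_i}$. Adding a scalar to such a vector means adding it to each entry.

A \emph{test product} for $\bs m$ is a function $g=\prod_{i\in I}g_i$, where $g_i$ is $\F^i_{m_i}$-measurable with values in $[-1,1]$. The \emph{cut norm} of a bounded function $Z$ is the function
$$\|Z\|_{\bs m}:=\sup_g|E_{\bs m}(Zg)|.$$
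We write $\|Z\|_{\bs m}^+$ for the supremum of $E_{\bs m}(Zg)$ over the test products with all $g_i\ge0$. For real $Z$, a test product $g$ for $\bs m$, $\bs m'\le\bs m$ and $j\notin I$, we have
\begin{equation}\label{eq:cut}
\|Zg\|_{\bs m}\le\|Z\|_{\bs m},\qquad\|Z\|_{\bs m'}\le E_{\bs m'}\|Z\|_{\bs m},\qquad E^j_k\|Z\|_{\bs m}\le\|Z\|_{(\bs m,k)}.
\end{equation}
For the last inequality, choose a nearly optimal test product separately for each value of the digits of $x_j$. Applying Cauchy--Schwarz once in each direction gives, also for complex $Z$,
\begin{equation}\label{eq:GCS}
\|Z\|_{\bs m}^{2^{\#I}}\le\mathbb E\prod_{\omega\in\{0,1\}^I}Z^{\omega}(x^\omega).
\end{equation}
Here $x_i^0,x_i^1$ are independent continuations of the first $m_i$ digits of $x_i$, the point $x^\omega$ has coordinates $x_i^{\omega_i}$ for $i\in I$, and $Z^\omega$ is $Z$ or its conjugate according to the parity of $|\omega|=\sum\omega_i$.

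\subsection{Lattices}
Let $S\ne\emptyset$ and $l=\#S$. Let $X_S$ be the space of unimodular lattices in $\R\times\R^S$, with coordinates $v_0$ and $v_i$, $i\in S$. We write $\overline F$ for the Haar mean of a function $F$ on $X_S$, $\Lambda^*$ for the dual lattice, and $\delta(\Lambda)$ for the first minimum in the supremum norm. Put
$$U(\xi)v:=(v_0,(v_i+\xi_iv_0)_i),\qquad\mathsf a:=\textup{diag}\big(b^{-l/(l+1)},b^{1/(l+1)},\dots,b^{1/(l+1)}\big).$$
For $\bs t\in\Z_{\ge0}^S$ we always write $t=\sum t_i$ and $s_i=t+t_i$. Define
$$\Lambda_{\bs t}(x):=\big\{\big(b^{-t}q,(b^{t_i}(qx_i+p_i))_i\big):q,p_i\in\Z\big\}.$$
Its dual consists of the vectors $\big(b^t(p-\bs q\cdot x),(b^{-t_i}q_i)_i\big)$ with $p\in\Z$, $\bs q\in\Z^S$. We have
\begin{equation}\label{eq:shift}
\Lambda_{\bs t}(x+\xi)=U\big((b^{s_i}\xi_i)_i\big)\Lambda_{\bs t}(x),\qquad\Lambda_{\bs t}(x)=\mathsf a^{(l+1)h}\Lambda_{\bs t-h}(x).
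\end{equation}

We use two known results. In both, $\mc S$ is the $C^k$-norm for a suitable $k=k(d)$, and $F,F'$ are smooth.
\begin{itemize}
\item[(a)] Decay of matrix coefficients (see \cite[\S3]{KM99}). For $\|\xi\|\ge1$, the mean of $F\cdot(F'\circ U(\xi))$ is $\overline F\,\overline{F'}+O(\mc S(F)\mc S(F')\|\xi\|^{-\eta})$.
\item[(b)] \cite[Theorem 1.3]{BHZ}. Let $g_1,g_2,\dots$ be independent copies of $\mathsf aU(\bs z/b)$, with $\bs z$ uniform in $\prod_{i\in S}\mc D_i$. Then $\mathbb EF(g_n\dotsm g_1\Lambda)=\overline F+O(\mc S(F)\delta(\Lambda)^{-C}b^{-\eta n})$ for all $\Lambda\in X_S$ and $n\geq1$.
\end{itemize}
In (b), the maps $\xi\mapsto(\xi+\bs z)/b$ have no common invariant proper affine subspace, as \cite{BHZ} requires. We have also used that the injectivity radius at $\Lambda$ is $\gg\delta(\Lambda)^C$.

We say that $F:X_S\to[-1,1]$ has \emph{complexity} $r\ge1$ if, for all $0<\varepsilon<1$, the Haar mean of $\sup_{\|g-1\|\le\varepsilon}|F(g\Lambda)-F(\Lambda)|$ is at most $b^r\varepsilon$. In that case $F\circ g$ has complexity $r+O(\log(2\|g\|))$. A product of $n$ such functions has complexity $r+\log_bn$. For a function defined by the lattice points in a region, the complexity is bounded by applying Siegel's formula (Appendix \ref{app}) to a neighbourhood of the boundary.

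\begin{lem}\label{lem:equi}
Let $F$ have complexity $r$.
\begin{itemize}
\item[(i)] For $\|\xi\|\ge1$, the mean of $F\cdot(F\circ U(\xi))$ is $(\overline F)^2+O(b^r\|\xi\|^{-\eta})$.
\item[(ii)] Let $0\le\rho\le h\le\min t_i$ be integers. The average of $F(\Lambda_{\bs t}(x))$ over the digits of the $x_i$, $i\in S$, in the positions $(s_i-(l+1)h,\,s_i-\rho]$ is
$$\overline F+O\big(\delta(\Lambda_{\bs t-h}(x))^{-C}b^{r+C\rho-\eta h}\big).$$
\end{itemize}
\end{lem}

\begin{proof}
By convolution, $F$ lies between two smooth functions of norm $O(\varepsilon^{-C})$ whose means differ by $O(b^r\varepsilon)$. Part (i) follows from (a) on optimising $\varepsilon$.

For (ii), let $x^0$ be obtained from $x$ by deleting the digits beyond $s_i-(l+1)h$. Then $\Lambda_{\bs t}(x)=\mathsf a^\rho U(\xi)g_n\dotsm g_1\Lambda_{\bs t-h}(x^0)$, where $n=(l+1)h-\rho\ge h$ and $\xi\in[0,1]^S$ is given by the digits beyond $s_i-\rho$. By \eqref{eq:shift}, $\delta(\Lambda_{\bs t-h}(x^0))\ge\delta(\Lambda_{\bs t-h}(x))/2$. Now apply (b) to smooth approximations of $F\circ\mathsf a^\rho U(\xi)$.
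\end{proof}

The next estimate goes back to \cite{KLW}. We include a short proof.

\begin{lem}\label{lem:nondiv}
Uniformly in $\bs t$ and $0<\varepsilon<1$, we have $\mu\{\delta(\Lambda_{\bs t})<\varepsilon\}\ll\varepsilon^\eta$.
\end{lem}

\begin{proof}
We use induction on $l$. Let $h=t_j=\min t_i$. Then $\delta(\Lambda_{\bs t-h})\ge\min(1,\delta(\Lambda'))$, where $\Lambda'$ is the lattice obtained by omitting the index $j$ (and $\Lambda'=\Z$ if $l=1$). So the claim holds for $\bs t-h$. If $b^{lh}\le\varepsilon^{-1/2}$, use $\delta(\Lambda_{\bs t})\ge b^{-lh}\delta(\Lambda_{\bs t-h})$. Otherwise apply Lemma \ref{lem:equi}(ii) to the indicator of $\{\delta<\varepsilon\}$, at the points where $\delta(\Lambda_{\bs t-h})$ exceeds a small power of $\varepsilon$.
\end{proof}

\subsection{Parameters}
Fix an integer $A$, large in terms of $d$, and then an integer $A'$, large in terms of $A$ and $K$. Put $n_0=5A'$. A \emph{window} is a function $N\mapsto4\lceil C\log N\rceil$. The notation $r\lll r'$ means that $r'/r$ is bounded, but sufficiently large in terms of $K$ and $A'$. Fix windows
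$$\log N\lll r_0\lll r_1\lll\dots\lll r_{n_0}\lll H\lll R\lll h_0\lll h_1\lll\dots\lll h_d\lll L.$$
Finally, fix $c_0>0$ small in terms of all these choices. In any one argument, windows are evaluated at large numbers of the same order of magnitude. Their values then agree up to $O(1)$, and we usually omit the variable.

\section{Dangerous Sets}

A \emph{type} $T$ is a set $S$ with $\#S\ge2$, labelled either simultaneous or dual. We write $\lambda_T$ for the corresponding function $\lambda_S$ or $\lambda_S^*$, and $\kappa_T=\kappa_{\#S}$. Fix numbers $c_T\in[0,c_0)$. For a type $T$ and $\bs t\in\Z_{\ge0}^S$ with $t$ large, put
$$\gamma:=(c_T+1/\log t)(t\log b)^{1-l}.$$
Define $\bs k\in\Z_{\ge0}^d$ by $k_i=s_i+H(t)$ for $i\in S$ and $k_i=0$ otherwise.

\begin{definition}
There are four kinds of \emph{holes}.
\begin{itemize}
\item[(I)] If $\min t_i\ge h_0$, let
$$\mc R:=\Big\{v:\ 1\le|v_i|<b\ (i\in S),\ \ |v_0|\prod_{i\in S}|v_i|\le\gamma\Big\}.$$
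Let $F_\nu$ be the indicator of the set of lattices $\Lambda$ such that $\Lambda$ (for a dual type, $\Lambda^*$) has a primitive vector in $\mc R$. The \emph{interior hole} $\nu=(T,\bs t)$ is the saturation at $\bs s+r_0$ of $\{x:F_\nu(\Lambda_{\bs t}(x))=1\}$.
\item[(B)] If $\min t_i<h_0$, the \emph{boundary hole} $(T,\bs t)$ is the saturation at $\bs k$ of the set of $x$ for which the first (for a dual type, the second) of the following systems has an integer solution:
\begin{gather}
0<|q|\le\gamma b^t,\qquad\langle qx_i\rangle\le b^{1-t_i}\ \ (i\in S);\label{eq:bsim}\\
\bs q\ne\bs0,\qquad|q_i|\le b^{t_i+1}\ \ (i\in S),\qquad\langle\bs q\cdot x\rangle\le\gamma b^{-t}.\label{eq:bdual}
\end{gather}
\item[(C)] For any $S\ne\emptyset$, the \emph{cusp hole} $(S,\bs t)$ is the saturation at $\bs k$ of $\{\delta(\Lambda_{\bs t})<t^{-A'}\}$. Here we put $\gamma=t^{-A'}$.
\item[(A)] An \emph{auxiliary hole} is a set $\mc E_m$ determined at $\bs k=(m,\dots,m)$. These sets, one for each $m$, are chosen in Section \ref{sec:proof}.
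\end{itemize}
We call $\bs k=\bs k(\nu)$ the \emph{location} of the hole $\nu$, and write $f_\nu$ for its indicator function.
\end{definition}

The non-zero coordinates of a location are within a factor $2$ of each other. Put
$$\sigma(\bs k):=\max\big\{\max_{i\ne j}(k_i+k_j),\ \tfrac32\max_ik_i\big\}.$$
If $\#S\ge2$, this is the sum of the two largest coordinates. The \emph{time} of a hole is $\sigma$ if the hole is interior, and $\sigma+3R(\sigma)$ otherwise.

To each hole of the first three kinds we attach a cusp hole, its \emph{anchor}. For an interior hole this is $(S,\bs t-h_0)$. For a boundary or cusp hole, choose $0\le e<d$ such that no $t_i$ lies in $[h_e,h_{e+1})$. This is possible because $\max t_i\ge h_d$. Put
$$S':=\{i\in S:t_i\ge h_{e+1}\},\qquad\bs t':=(t_i)_{i\in S'}.$$
The anchor is then $(S',\bs t'-h_{e+1})$. The non-zero coordinates of the location of an anchor are smaller than those of the hole by at least $2h_0$, and in the second case by at least $2h_{e+1}$. In particular, the anchor has smaller time. A point is \emph{tame} for a family of holes if it lies in none of their anchors.

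The following is the form of the multiplicative Dani correspondence of \cite{FK} that we need.

\begin{lem}\label{lem:dani}
\textup{(i)} If $x$ lies in only finitely many holes of kinds \textup{(I)}, \textup{(B)}, \textup{(C)}, then $\lambda_T(x)\ge c_T$ for all $T$.

\textup{(ii)} If $\lambda_T(x)>c_T$, then $x$ lies in only finitely many interior holes of type $T$, and in only finitely many of their anchors.
\end{lem}

\begin{proof}
By Minkowski's theorem, $\delta(\Lambda)\ll\delta(\Lambda^*)^{1/l}$ and $\delta(\Lambda^*)\ll\delta(\Lambda)^{1/l}$.

(i) The numbers $1,x_1,\dots,x_d$ are rationally independent. Otherwise $\delta(\Lambda_{\bs t}(x)^*)$ would decay exponentially along the diagonal, and $x$ would lie in infinitely many cusp holes. Suppose that $\lambda_T(x)<c'<c_T$. Dividing by common factors, we find infinitely many primitive integer vectors for which the defining product is less than $c'$.

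In the simultaneous case, define $t_i$ by $b^{-t_i}\le|qx_i+p_i|<b^{1-t_i}$. Then $q\prod|qx_i+p_i|\le\gamma$. This is clear if $\log q\ge(c'/c_T)^{1/(l-1)}t\log b$, and otherwise the product is exponentially small in $t$. In the dual case, take $t_i=\lfloor\log_b\max(1,|q_i|)\rfloor$. Then $\Pi_+(\bs q)\ge b^t$, so $\Pi_+(\bs q)\langle\bs q\cdot x\rangle\le\gamma$. In both cases $x$ lies in the hole $(T,\bs t)$, and $t\to\infty$.

(ii) If $x$ lies in the interior hole $(T,\bs t)$, we get an integer vector of height $|q|$ or $\Pi_+(\bs q)$ at most $O(b^t)$ whose product, without the logarithm, is at most $(1+o(1))\gamma$. Infinitely many such holes would give $\lambda_T(x)\le c_T$. Likewise, $\lambda_T(x)>0$ implies that $\Lambda_{\bs t}(x)$ or its dual has first minimum $\gg t^{1-l}$. Hence $\delta(\Lambda_{\bs t}(x))\gg t^{-d^2}$, which deals with the anchors.
\end{proof}

Theorem \ref{thm:2} now reduces to two statements.

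\begin{prop}\label{prop:upper}
Let $\mc T$ be a set of types and let $\tau_0$ be large. The set of points avoiding all interior holes with type in $\mc T$ and time at least $\tau_0$, as well as their anchors, has upper box dimension at most $\dim K-\sum_{T\in\mc T}\kappa_Tc_T$.
\end{prop}

\begin{prop}\label{prop:lower}
Let $Q\subset\Sigma$ be a cylinder. Let $\mc Z\subset K$ be a countable union of sets of Hausdorff dimension less than $\dim K-\sum_T\kappa_Tc_T$, the sum being over all types. Then some $x\in Q$ with $x\notin\mc Z$ lies in only finitely many holes of kinds \textup{(I)}, \textup{(B)}, \textup{(C)}.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $D=\dim K-\sum\kappa_Tc_T$. Apply Lemma \ref{lem:dani}(ii) and Proposition \ref{prop:upper} to the types with $c_T>0$, with slightly smaller constants. It follows that the set where $\lambda_T\ge c_T$ for all $T$ has packing dimension at most $D$. By the same bound, its subset $\mc Z_0$ on which some inequality is strict is a countable union of sets of dimension less than $D$.

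Choose a cylinder $Q$ inside $\mc O$. If the level set $\mc Z_1$ of the theorem had Hausdorff dimension less than $D$, then Proposition \ref{prop:lower} with $\mc Z=\mc Z_0\cup\mc Z_1$ would contradict Lemma \ref{lem:dani}(i).
\end{proof}

From now on we fix $\mc T$, a cylinder $Q$, and a number $\tau_0$ that is sufficiently large in terms of $Q$ and the parameters. We only consider interior, boundary and auxiliary holes of time at least $\tau_0$, and only types in $\mc T$.

\section{Counting on Average}\label{sec:count}

\subsection{Interior Holes}

\begin{lem}\label{lem:local}
For every $M$ there is $C=C(M,A',K)$ with the following property. Let $t$ be large, let $F$ have complexity $r\ge\log t$, and let $Cr\le r'\le h\le\min t_i$. Then
$$E_{\bs s-(l+1)h}\big\|F(\Lambda_{\bs t})-\overline F\big\|_{\bs s-r'}\le b^{-Mr}$$
at every point where $\delta(\Lambda_{\bs t-h})\ge t^{-A'}$.
\end{lem}

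\begin{proof}
Say $S=\{1,\dots,l\}$, and put $F_0=(F-\overline F)/2$. Take $\rho_0=r$ and integers $\rho_1,\dots,\rho_l$, each about a large constant times the previous one. By \eqref{eq:cut} we may replace the cut $\bs s-r'$ by $(s_i-\rho_i)_i$. By \eqref{eq:GCS} and Jensen's inequality, it suffices to bound the mean of
$$\prod_\omega F_0(\Lambda_{\bs t}(x^\omega))=F_l(\Lambda_{\bs t}(x^{\bs0})),\qquad F_i:=F_{i-1}\cdot\big(F_{i-1}\circ U(\Delta_i\bs e_i)\big),\quad\Delta_i:=b^{s_i}(x_i^1-x_i^0).$$
Condition on the digits beyond the positions $s_i-\rho_l$. This fixes the $\Delta_i$. We have $|\Delta_i|\le b^{\rho_i}$, so $F_i$ has complexity $O(\rho_i)$. By Lemma \ref{lem:equi}(ii), the conditional mean is $\overline{F_l}+O(t^{CA'}b^{C\rho_l-\eta h})$.

By \eqref{eq:frost}, outside an event of probability $O(b^{-\eta\rho_1})$ we have $|\Delta_i|\ge b^{\rho_i/2}$ for all $i$. Lemma \ref{lem:equi}(i) then gives $\overline{F_i}=(\overline{F_{i-1}})^2+O(b^{C\rho_{i-1}-\eta\rho_i})$. Since $\overline{F_0}=0$, the lemma follows.
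\end{proof}

Order the interior holes with a given $S$, simultaneous and dual together, by increasing $t$, breaking ties arbitrarily. Denote this order by $\lhd$. For $\nu'\lhd\nu$, call $\max_{i\in S}(s_i-s_i')\ge0$ the \emph{depth} of $\nu'$ below $\nu$. Since $\sum s_i'\le\sum s_i$, the distance $\|\bs s-\bs s'\|$ is at most $d$ times the depth. Let $Y_\nu$ be the product of $1-f_{\nu'}$ over all $\nu'\lhd\nu$ of depth less than $r_{n_0}$.

\begin{lem}\label{lem:weights}
For each interior hole $\nu$ there is a number $p_\nu=(1+o(1))\overline{F_\nu}$ such that the function
$$u_\nu:=\frac{(p_\nu-f_\nu)Y_\nu}{1-p_\nu}$$
satisfies $E_{\bs s-(l+1)h_0}\|u_\nu\|_{\bs s-r_{n_0}/2}\le t^{-A'}$ at all points tame for $\nu$.
\end{lem}

\begin{proof}
Write $n=n_0$, $E=E_{\bs s-(l+1)h_0}$ and $[Z]=E\|Z\|_{\bs s-r_n/2}$, evaluated at a tame point. Divide the holes occurring in $Y_\nu$ into shells. The first shell consists of those of depth less than $r_1$, and the $j$-th, for $2\le j\le n$, of those with depth in $[r_{j-1},r_j)$. Let $B_j$ be the indicator of the union of the $j$-th shell, and let $B_0=f_\nu$. Put $Y_j=\prod_{j\le j'\le n}(1-B_{j'})$, so that $Y_1=Y_\nu$.

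In the product $B_j\dotsm B_m$, replace each hole by the set of which it is the saturation. The result is a function of $\Lambda_{\bs t}$ of complexity $O(r_m)$. Let $\beta_{jm}$ be its Haar mean. The replacement matters only if one of $O(\log^dt)$ lattices has a vector within $O(b^{-r_0})$ of the boundary of its region $\mc R$. By Siegel's formula and Lemma \ref{lem:equi}(ii), this has $E$-probability at most $t^{-3A'}$.

Any product $g$ of factors $1-B_{j'}$ with $j'\ge m+2$ is a test product for $\bs s-r_{m+1}/2$. So Lemma \ref{lem:local} and \eqref{eq:cut} give
\begin{equation}\label{eq:shell}
\big[(B_j\dotsm B_m-\beta_{jm})g\big]\le t^{-2A'}\qquad(0\le j\le m<n).
\end{equation}
Let $\varepsilon=t^{-1/2}$. Each hole has Haar measure $O(1/t)$, so $\beta_{jj}$ and $EB_j$ are at most $\varepsilon$. Using \eqref{eq:shell} repeatedly on $B_jB_{j+2}B_{j+4}\dotsm$, we see that $E(B_j\dotsm B_m)$ and $\beta_{jm}$ are $O(\varepsilon^{(m-j+1)/2})$.

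Define $\pi_n=0$ and, for $j=n-1,\dots,0$,
$$\pi_j:=\sum_{m=j}^{n-1}(-1)^{m-j}\beta_{jm}\prod_{j'=j+1}^{m+1}(1-\pi_{j'})^{-1}=O(\varepsilon^{1/2}).$$
We claim that
\begin{equation}\label{eq:ratio}
[(B_j-\pi_j)Y_{j+1}]=[(1-\pi_j)Y_{j+1}-Y_j]\ll\varepsilon^{(n-j+1)/2}.
\end{equation}
This is clear for $j=n$. For smaller $j$ we use downward induction and the telescoping identity
$$B_jY_{j+1}=\sum_{m=j}^n(-1)^{m-j}B_j\dotsm B_mY_{m+2}.$$
The term $m=n$ is absorbed in the error. In every other term, replace $B_j\dotsm B_m$ by $\beta_{jm}$, using \eqref{eq:shell}. Then replace $Y_{m+2}$ by $Y_{j+1}\prod_{j'=j+1}^{m+1}(1-\pi_{j'})^{-1}$. By the inductive hypothesis this costs $O(\beta_{jm}\varepsilon^{(n-m)/2})$, and \eqref{eq:ratio} follows.

Take $p_\nu=\pi_0$. Then \eqref{eq:ratio} gives the required bound. Finally, $\pi_0=(1+o(1))\beta_{00}+O(\beta_{01})$, and $\beta_{01}=o(\beta_{00})$ by Lemma \ref{lem:pairs}.
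\end{proof}

The \emph{weight} of an interior hole is $w_\nu:=1+u_\nu$. For any other hole we put $w_\nu:=1-f_\nu$. Each weight is determined at $\bs k(\nu)$. For interior holes,
\begin{equation}\label{eq:w}
0\le w_\nu\le(1-p_\nu)^{-1},\qquad|u_\nu|\le\min(1,4p_\nu-u_\nu).
\end{equation}
If $x$ lies in no interior hole, then $w_\nu(x)=(1-p_\nu)^{-1}$ for all interior $\nu$. Otherwise some weight vanishes at $x$, namely that of a $\lhd$-first hole containing $x$. For a finite family $\mc C$ we write $u_{\mc C}=\prod_{\mc C}u_\nu$ and $W_{\mc C}=\prod_{\mc C}w_\nu$.

\begin{cor}\label{cor:mult}
Let $\mc C$ be a finite family of interior holes with the same $S$, and let $\nu$ be its $\lhd$-last element. Then the bound of Lemma \ref{lem:weights} holds with $u_{\mc C}$ in place of $u_\nu$.
\end{cor}

\begin{proof}
The function $u_{\mc C\setminus\{\nu\}}$ is a product of factors bounded by $1$, each of which is a function of a single $f_{\nu'}$ with $\nu'\lhd\nu$. Where $u_\nu\ne0$, the $f_{\nu'}$ of depth less than $r_{n_0}$ vanish. Each of the others is $\F^i_{s_i-r_{n_0}/2}$-measurable for some $i\in S$. So $u_{\mc C}$ is $u_\nu$ times a test product.
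\end{proof}

Let $P(m)$ be the sum of $-\log(1-p_\nu)$ over the interior holes with $\max k_i\le m$. The region $\mc R$ has volume $2\gamma(2\log b)^l$, so Lemma \ref{lem:pairs} gives
$$p_\nu\sim\frac{2^l\log b}{\zeta(l+1)}\,(c_T+1/\log t)\,t^{1-l}.$$
Writing $\bs t=t\bs y$ and summing over $t(1+\max y_i)\le m-O(\log m)$, we find
\begin{equation}\label{eq:P}
P(m)=\Big(\sum_{T\in\mc T}\kappa_Tc_T+o(1)\Big)m\log b.
\end{equation}

\subsection{Boundary and Cusp Holes}

\begin{lem}\label{lem:boundary}
There is a constant $C_1$ with the following property. Let $\nu$ be a boundary or cusp hole with $t$ large, let $e$ and $S'$ be as in the definition of its anchor, and put $\rho=h_{e+1}/2$. There is $\bs m\in\N^S$, with $k_i-L/2\le m_i\le k_i$ on $S$ and $m_i\le k_i-\rho$ on $S'$, such that for all non-empty $I\subset S'$
$$E_{\bs m}\|f_\nu-C_1\gamma\|^+_{(k_i-\rho)_{i\in I}}\le t^{-A'}$$
at all points tame for $\nu$.
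\end{lem}

\begin{proof}
Say $S'=\{1,\dots,l'\}$. Put $J=S\setminus S'$, $r=h_e$ and $\Lambda'=\Lambda_{\bs t'}(x)$. Note that $t-t'\le dr$ and $\gamma\ge b^{-r}$. Let $\chi$ be the indicator of $\{\delta\ge b^{-r}\}$ on $X_{S'}$. We claim that
\begin{equation}\label{eq:major}
f_\nu\le F(\Lambda')+\textup{Re}\sum_{\bs y}Z_{\bs y},\qquad Z_{\bs y}:=\chi(\Lambda')\sum_{v\in\Lambda'\setminus\{0\}}\phi_{\bs y}(v)\exp(2\pi\mathrm i\,b^{t'}v_0\,\bs y\cdot x_J),
\end{equation}
where:
\begin{itemize}
\item $\overline F\le C_1\gamma$, and $b^{-O(r)}F$ has complexity $O(r)$;
\item $\bs y$ runs over non-zero vectors in $\Z^J$ of size $b^{O(r)}$;
\item $\phi_{\bs y}$ is bounded by $b^{O(r)}$ and supported in the ball of radius $b^{O(r)}$.
\end{itemize}
We include $1-\chi$ in $F$, as its mean is $O(b^{-r})$. It remains to bound $\chi f_\nu$. By \eqref{eq:shift}, saturation at most doubles the bounds in \eqref{eq:bsim} and \eqref{eq:bdual}, and the points of a cusp hole satisfy \eqref{eq:bsim} with doubled bounds.

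In the case \eqref{eq:bsim}, majorise the condition on $\langle qx_j\rangle$, $j\in J$, by a multiple of a Fej\'er kernel, of degree at most $b^{t_j}$ and with coefficients $O(b^{-t_j})$. The other conditions say that a non-zero $v\in\Lambda'$, with $q=b^{t'}v_0$, lies in a box of volume $O(\gamma b^{t-t'})$. Summing over $v$ and expanding gives \eqref{eq:major}. The zero frequency goes into $F$, and has mean $O(\gamma)$ by Siegel's formula.

In the case \eqref{eq:bdual}, fix $\bs y=(q_j)_{j\in J}$. There are $O(b^{t-t'})$ choices. The condition says that $(\Lambda')^*-b^{t'}(\bs y\cdot x_J)\bs e_0$ meets a box of volume $O(\gamma b^{t'-t})$, in a non-zero vector if $\bs y=\bs0$. For $\bs y=\bs0$ we put the indicator of this event into $F$. For $\bs y\ne\bs0$ we majorise the box by a Schwartz function $\psi\ge0$ of comparable integral, with $\hat\psi$ supported in a ball of radius $b^{O(r)}$, and apply Poisson summation. The terms $\hat\psi(0)$ add up to $O(\gamma)$ and go into $F$. This proves \eqref{eq:major}.

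Choose integers $r=\rho_0\lll\rho_1\lll\dots\lll\rho_{l'}\lll\rho_*\lll h_{e+1}$. Let $m_i=s_i'-(l'+1)h_{e+1}$ on $S'$, and $m_j=t'-\rho_*$ on $J$. Lemma \ref{lem:local} deals with $F(\Lambda')-\overline F$. By \eqref{eq:cut}, it is then enough to show that
\begin{equation}\label{eq:twist}
E_{\bs m}\|Z_{\bs y}\|_{(s_i'-\rho_i)_{i\in S'}}\le b^{-Mr}
\end{equation}
for a prescribed constant $M$.

Apply \eqref{eq:GCS}, with $\Delta_i$ as in the proof of Lemma \ref{lem:local}. As there, we may assume that $b^{\rho_i/2}\le|\Delta_i|\le b^{\rho_i}$. Let $\Lambda=\Lambda_{\bs t'}(x^{\bs0})$. Owing to $\chi$, the product in \eqref{eq:GCS} is a sum over $b^{O(r)}$ tuples $(v^\omega)$ of non-zero vectors of $\Lambda$ with $\|U((\omega_i\Delta_i)_i)v^\omega\|\le b^{O(r)}$. Pick $j\in J$ with $y_j\ne0$. After averaging over the digits of $x_j$ beyond $m_j$, each tuple contributes at most
$$b^{O(r)}|\hat\mu_j(b^{\rho_*}y_jz_0)|,\qquad z:=\sum_\omega(-1)^{|\omega|}v^\omega\in\Lambda.$$

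Let $z^{(i)}$ be the part of this sum in which $\omega$ is supported on $\{1,\dots,i\}$. Then $z^{(0)}\ne0$ and $\|z^{(i)}\|\le b^{C\rho_i}$. Suppose that $z=0$, and take the first $i$ with $z^{(i)}=0$. The non-zero vector $v=z^{(i-1)}$ then equals the analogous sum with $\omega_i=1$, so $\|U(\Delta_i\bs e_i)v\|\le b^{C\rho_{i-1}}$. Hence
\begin{equation}\label{eq:flat}
0<\|v\|\le b^{C\rho_{i-1}},\qquad|v_0|\le2b^{C\rho_{i-1}-\rho_i/2}.
\end{equation}

Put $G(\Lambda)=1$ if $\Lambda$ contains a vector satisfying \eqref{eq:flat} for some $i$. Otherwise let $G(\Lambda)$ be the maximum of $|\hat\mu_j(b^{\rho_*}y_jv_0)|$ over $v\in\Lambda$ with $0<\|v\|\le b^{C\rho_{l'}}$. The total contribution of the tuples is at most $b^{O(r)}G(\Lambda)$. The function $G$ has complexity $O(\rho_*)$. By Siegel's formula and \eqref{eq:frost},
$$\overline G\ll\sum_ib^{C\rho_{i-1}-\rho_i/2}+b^{C\rho_{l'}-\eta\rho_*}.$$
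Now Lemma \ref{lem:equi}(ii) gives \eqref{eq:twist}.
\end{proof}

\section{Setup of the Removing Procedure}\label{sec:setup}

There are $O(k^{l-1})$ holes of a given type with $k_i=k>0$, and $p_\nu\ll c_0t^{1-l}$. This gives the first of the two bounds below, since $c_0$ is small. The second is obtained in the same way. In both, $k$ and $N$ are at least $\tau_0/200$.
\begin{itemize}
\item[(W1)] If all holes in $\mc C$ satisfy $|k_i-k|\le10L(k)$ for a fixed $i$, then $W_{\mc C}\le k$.
\item[(W2)] If two fixed coordinates of the location are confined to intervals of length $O(L)$ around values $\asymp N$, then $\sum p_\nu\le N^{-2/3}$ over the interior holes concerned. In particular, any product of their weights is at most $1+o(1)$.
\end{itemize}

\begin{definition}
A set $B$ is \emph{$\varepsilon$-thin at} $(i,k)$ if $B\in\F^i_{k+L}$ and $E^i_{k-L}1_B\le\varepsilon$ everywhere, where $L=L(k)$. The \emph{positions} of a family of holes are the pairs $(i,k_i(\nu))$ with $k_i(\nu)>0$. A function $\Phi\ge0$ is \emph{$\varepsilon$-small} for the family if there are $\varepsilon$-thin sets, one at each of its positions, such that $\Phi\le\varepsilon$ at all tame points outside them.
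\end{definition}

A sum of $n$ functions that are $\varepsilon$-small is $n\varepsilon$-small. We shall often use the following rule, in which $(i,k)$ is a position of the family and $a\ge k-L$.
\begin{itemize}
\item[(M)] If $\Phi\ge0$ is $\F^i_{k+L}$-measurable and $E^i_a\Phi$ is $\varepsilon$-small, with $\varepsilon\le1$, then $\Phi$ is $2\sqrt\varepsilon$-small.
\end{itemize}
Indeed, the set $\{\Phi>\sqrt\varepsilon,\ E^i_a\Phi\le\varepsilon\}$ is $\sqrt\varepsilon$-thin by Markov's inequality. For example, the function $\|f_\nu-C_1\gamma\|^+$ of Lemma \ref{lem:boundary} is $t^{-2A}$-small for $\{\nu\}$. If $\nu$ is a cusp hole, so is $f_\nu$ itself.

\subsection{Two Directions at a Time}

\begin{lem}\label{lem:corner}
Let $\nu$ be an interior hole, let $N\asymp t$, and let $i\ne j$ belong to its set $S$. Let $\mc N$ be a family of other interior holes with $|k_i'-k_i|\le R$ and $|k_j'-k_j|\le R$. Put $\bs m=(k_i-R,k_j-R)$ and $\Phi=\|u_\nu W_{\mc N}\|_{\bs m}$. Then $\Phi$ and $E_{\bs m-4R}\Phi$ are $N^{-4A}$-small for $\mc N\cup\{\nu\}$.
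\end{lem}

\begin{proof}
Let $E=E_{\bs m-4R}$ and $n=40A$. Expand $W_{\mc N}$ up to order $n$. Each remainder term is a product of $n$ of the $u_{\nu'}$ and of some weights. By \eqref{eq:w} and (W2),
$$E\Phi\le\sum_{\#\mc C<n}E\|u_\nu u_{\mc C}\|_{\bs m}+2\sum_{\#\mc C=n}E\prod_{\nu'\in\mc C}(4p_{\nu'}-u_{\nu'}),$$
where $\mc C\subset\mc N$. Expand the last product. The constant terms add up to at most $2(4N^{-2/3})^n\le N^{-21A}$. There are $N^{O(n)}$ other terms on the right. Each is at most twice some $E\|u_{\mc C}\|_{\bs m'}$, where $\bs m'$ is $\bs m$ or $\bs m-4R$, $\#\mc C\le n$, and some hole of $\mc C$ has its $i$-th and $j$-th coordinates at least $\bs m'+R$. We show that such a function is $O(N^{-A'/4^d})$-small. Since $A'$ is large, $E\Phi$ is then $N^{-20A}$-small, and two applications of (M) finish the proof.

By the pigeonhole principle there is $0\le\theta\le R-4H$ such that no hole of $\mc C$ has $\min(k_i'-m_i',k_j'-m_j')$ in $(\theta,\theta+3H]$. By \eqref{eq:cut}, we may raise the cut to $\bs m'+\theta$ and discard the holes below this gap, since they form a test product. At least one hole remains.

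Now take the other directions $i'$ in turn. Let $k$ be the largest $i'$-th coordinate of a remaining hole. If $k=0$, do nothing. Otherwise choose $a\in[k-R,k-4H]$ such that no remaining hole has its $i'$-th coordinate in $(a,a+3H]$. The function to be estimated is $\F^{i'}_k$-measurable, so by (M) it suffices to estimate its image under $E^{i'}_a$. By \eqref{eq:cut}, this allows us to add the entry $a$ to the cut and to discard the holes below $a$.

At the end we have a non-empty family of holes with the same $S$, and a cut indexed by this $S$ that lies at least $3H$ below all of them. By \eqref{eq:cut} and Corollary \ref{cor:mult}, the resulting function has average $O(N^{-A'})$ at tame points, where the average is the one belonging to the $\lhd$-last hole. We may dominate the function by the corresponding one for that hole alone, which is determined at its location. At most $d$ further applications of (M) complete the argument.
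\end{proof}

\subsection{Integration along a Fibre}

\begin{lem}\label{lem:fibre}
Let $\K$ be a finite family of interior holes, all with $k_i>0$. There is a set $G=G_i(\K)$, depending only on the digits on which the weights of $\K$ depend, with the following properties.
\begin{itemize}
\item[(i)] If $a\ge\tau_0/200$ and $k_i>a$ for all holes of $\K$, then $E^i_a(W_{\K}1_G)\le2a$.
\item[(ii)] The points outside $G$ that are tame for $\K$ are covered by sets $B_{j,k}$, where $(j,k)$ runs over the positions of $\K$ and $B_{j,k}$ is $k^{-A}$-thin at $(j,k)$.
\end{itemize}
\end{lem}

\begin{proof}
For a hole of $\K$ write $k=k_i$, $k^-=k-5R(k)$ and $k^*=\max_{j\ne i}k_j$. List the holes as $\nu_1,\nu_2,\dots$ by increasing $k+k^*$. We define sets $G_n\in\F^i_{k^-(\nu_n)}$ recursively, and put
$$V_n(a,a'):=\prod\big\{w_{\nu_{n'}}1_{G_{n'}}:\ n'\le n,\ \ k^-(\nu_{n'})\ge a,\ \ k(\nu_{n'})\le a'\big\}.$$
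Let $k,k^-,k^*$ and $R=R(k)$ refer to $\nu=\nu_n$. For $a\le k^-$ and $a'\ge k$, let $Z_{a,a'}$ be the product of the following factors of $V_{n-1}(a,a')$: the weights with $k(\nu_{n'})>k-R$, and the indicators with $k^-(\nu_{n'})>k-R$. There are only $O(k^2)$ different functions $Z_{a,a'}$. Define
$$G_n:=\Big\{E^i_{k^-}\big|E^i_{k-R}(u_\nu Z_{a,a'})\big|\le k^{-d-3}\ \text{ for all }a,a'\Big\},\qquad G:=\bigcap_nG_n.$$

For such $a,a'$ we have $V_{n-1}(a,a')=V_{n-1}(a,k^-)\,Z'\,Z_{a,a'}$, where $Z'$ is $\F^i_{k-R}$-measurable and $0\le Z'\le k$ by (W1). Since $V_n\le V_{n-1}(1+1_{G_n}u_\nu)$, it follows that
$$E^i_aV_n(a,a')\le E^i_aV_{n-1}(a,a')+k^{-d-2}E^i_aV_{n-1}(a,k^-).$$
For other $a,a'$ we have $V_n=V_{n-1}$. The sum of $k^{-d-2}$ over all holes is less than $1/2$. By induction,
\begin{equation}\label{eq:V}
E^i_aV_n(a,a')\le2\qquad\text{for all }n,a,a'.
\end{equation}
This gives (i), the holes with $k^-<a<k$ being covered by (W1).

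For (ii), we first check by induction that $G_n\in\F^j_{k^*+R}$ for all $j\ne i$. By the choice of order, a hole whose weight occurs in $Z_{a,a'}$ has $k^*(\nu_{n'})<k^*+R$. A hole whose indicator occurs has $k^*(\nu_{n'})\le k^*-3R$. So these indicators are even $\F^j_{k^*-R}$-measurable, and the claim follows.

Now choose $j\neq i$ with $k_j(\nu)=k^*$. Write $Z_{a,a'}=W_{\mc N}\Psi$, where $\mc N$ consists of the holes occurring in $Z_{a,a'}$ whose $j$-th coordinate exceeds $k^*-R$. Then $\mc N$ is as in Lemma \ref{lem:corner}, and $\Psi$ is $\F^j_{k^*-R}$-measurable. By (W1), $\Psi\le kV_{n-1}(k+R,a')$, so $E^i_{k+R}\Psi\le2k$ by \eqref{eq:V}. Since $u_\nu W_{\mc N}$ is $\F^i_{k+R}$-measurable, we obtain
$$E^j_{k^*-R}\big|E^i_{k-R}(u_\nu Z_{a,a'})\big|\le2k\,\|u_\nu W_{\mc N}\|_{(k-R,k^*-R)}.$$
Apply $E^i_{k^-}E^j_{k^*-5R}$, Lemma \ref{lem:corner}, and (M) in direction $j$. This shows that each function in the definition of $G_n$ is $k^{1-2A}$-small, with thin sets at positions of size $\asymp k$. A given position receives $O(k^{d+2})$ thin sets in all, and their union is as required.
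\end{proof}

\subsection{Thin Sets Carry Little Weight}

For a finite family $\K$ of holes of any kind, put
$$M(\K):=\int_QW_{\K}\,d\mu,\qquad\K_m:=\{\nu\in\K:\max_i k_i(\nu)\le m\}.$$

\begin{prop}\label{prop:UI}
Let $B$ be $\varepsilon$-thin at $(i_1,\ell_1)$, where $\ell_1\ge\tau_0/10$ and $\varepsilon\le1$. Suppose that
$$M(\K_m)\le\Gamma\exp(\log^2\ell_1-\log^2m)\qquad\text{for }1\le m\le\ell_1/10.$$
Let $\Omega$ be the set of points tame for the interior holes of $\K$. Then
$$\int_{Q\cap\Omega\cap B}W_{\K}\,d\mu\le\ell_1^{C}\varepsilon^{1/d}\,\Gamma,$$
where $C$ depends only on $d$.
\end{prop}

\begin{proof}
A \emph{record} $\omega$ is a finite sequence of pairs $(i_n,\ell_n)$ beginning with $(i_1,\ell_1)$. Put $m=m(\omega)=\lfloor\min_n\ell_n/10\rfloor$. Let $\K(\omega)$ consist of the interior holes of $\K\setminus\K_m$ with $|k_{i_n}-\ell_n|>5L(\ell_n)$ for all $n$. For each direction $i$ we consider two sorts of subfamilies of $\{\nu\in\K(\omega):k_i>m\}$:
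\begin{itemize}
\item the \emph{segments} into which it is divided, according to $k_i$, by the $\ell_n$ with $i_n=i$;
\item for each set $I$ of other directions, the holes with $k_j\le m$ for all $j\in I$.
\end{itemize}
Let $G(\omega)$ be the intersection of the sets $G_i$ of all these subfamilies, over all $i$. A position $(j,k)$ belongs to $O(k)$ of the subfamilies. By Lemma \ref{lem:fibre}(ii), $\Omega\setminus G(\omega)$ is therefore covered by sets $B_{j,k}(\omega)$ that are $k^{2-A}$-thin at positions $(j,k)$ of $\K(\omega)$. These positions satisfy $k\ge\max(m/2,\tau_0/4)$.

Let $x\in\Omega\cap B$, and start with the record of length one. As long as $x\notin G(\omega)$, append a position $(j,k)$ with $x\in B_{j,k}(\omega)$. No position is repeated, so the process stops. Hence $\Omega\cap B$ is covered by the sets $G(\omega)\cap\bigcap_nB_n$, over the records $\omega$ that arise. Here $B_1=B$, and $B_n$ is determined by $\omega$ and is $\varepsilon_n$-thin at $(i_n,\ell_n)$, with $\varepsilon_1=\varepsilon$ and $\varepsilon_n=\ell_n^{2-A}$ for $n\ge2$. The intervals $[\ell_n-L,\ell_n+L]$ belonging to the same direction are disjoint.

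Fix such a record. By (W1), $W_{\K}\le W_{\K_m}W_{\K(\omega)}\prod_n\ell_n$. Choose $i$ with $\prod_{i_n=i}\varepsilon_n\le\prod_n\varepsilon_n^{1/d}$. We integrate out the digits of $x_i$ beyond $m$, from the top down, keeping only the indicators needed in what follows. Alternately, we use Lemma \ref{lem:fibre}(i) for a segment and the thinness of a set $B_n$ with $i_n=i$. At each step the remaining factors do not depend on the digits being integrated. We then integrate out the digits beyond $m$ of the other coordinates, one coordinate at a time, using the subfamilies of the second sort. Since $Q$ is determined by the first $m$ digits, the record contributes at most
$$M(\K_m)\,(2m)^d\prod_n4\ell_n^2\varepsilon_n^{1/d}.$$

When appending $\ell_n$ lowers $m$, it does so by a factor of at most $21$, and $\log^2m$ drops by $O(\log\ell_n)$. Thus $M(\K_m)\le\Gamma\prod_n\ell_n^{O(1)}$, with an absolute implied constant. Summing over all records, we get at most
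$$\ell_1^C\varepsilon^{1/d}\,\Gamma\sum_{n\ge0}\Big(d\sum_{\ell\ge\tau_0/4}\ell^{C-A/d}\Big)^n,$$
with $C=C(d)$. Since $A$ is large, the series is at most $2$.
\end{proof}

\section{Proof of Propositions \ref{prop:upper} and \ref{prop:lower}}\label{sec:proof}

\subsection{Proof of Proposition \ref{prop:upper}}
Let $\K$ be the family of interior holes with $\max k_i\le m$. Apply Proposition \ref{prop:UI} with $Q=B=\Sigma$, $\ell_1=\lceil\tau_0/10\rceil$ and $\varepsilon=\Gamma=1$. We find that $\int_\Omega W_{\K}\,d\mu$ is bounded independently of $m$. If a cylinder of level $m$ meets the set in question, then it lies in $\Omega$ and $W_{\K}=e^{P(m)}$ on it. So there are $O(b^{m\dim K}e^{-P(m)})$ such cylinders, and \eqref{eq:P} concludes the proof.\qed

\subsection{Proof of Proposition \ref{prop:lower}}
Let $\mc T$ consist of all types. By Lemma \ref{lem:nondiv}, there is $t_*$ such that the cusp holes with $t\ge t_*$ have total measure at most $\mu(Q)/2$. We use only these cusp holes, and take $\tau_0$ large in terms of $t_*$. The cusp holes of time less than $\tau_0$ are called \emph{initial}.

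By \eqref{eq:P}, the $n$-th set making up $\mc Z$ can be covered by cylinders of levels $m\ge\tau_0$ in such a way that those of level $m$ have total measure at most $2^{-n}e^{-P(m)-\sqrt m}$. So we can choose auxiliary holes that cover the preimage of $\mc Z$ in $\Sigma$ and satisfy
\begin{equation}\label{eq:aux}
\mu(\mc E_m)\le e^{-P(m)-\sqrt m}.
\end{equation}

A finite family of holes is \emph{admissible} if it contains the anchors of all its members that are neither initial nor auxiliary. Admissibility is preserved if we keep only the holes up to a given time, or only those with location in a downward closed subset of $\Z_{\ge0}^d$. If $\K$ is admissible, then $W_{\K}$ vanishes on all these anchors.

\begin{lem}\label{lem:mass}
Let $\K\cup\{\nu\}$ be admissible, where $\nu\notin\K$ has time $N\ge\tau_0$ and all holes of $\K$ have time at most $N$. Then
$$|M(\K\cup\{\nu\})-M(\K)|\le\begin{cases}9C_1\gamma(\nu)M(\K)&\text{if $\nu$ is a boundary hole,}\\N^{-d-2}M(\K)&\text{otherwise.}\end{cases}$$
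\end{lem}

The lemma implies Proposition \ref{prop:lower}. Indeed, the family $\K$ of all holes up to a given time is admissible, so $M(\K)>0$. The sets $Q\cap\{W_{\K}>0\}$ are thus non-empty, compact and nested. At a point of their intersection all weights are positive. Such a point lies in none of the holes in use, and in particular not in $\mc Z$.

\begin{proof}[Proof of Lemma \ref{lem:mass}]
We use induction on $\#\K$, and begin with two consequences of the inductive hypothesis.

Let $\K'\subset\K$ be admissible and contain all holes of $\K$ of time less than $m$, where $1\le m\le N$. Build up both families in order of time. The initial holes remove at most half of $Q$, and there are $O(n^{d-1})$ holes with time in $[n,n+1)$. Therefore
\begin{equation}\label{eq:compare}
M(\K')\le3\exp\Big(20C_1\sum\gamma(\nu')\Big)M(\K)\le9\exp(\log^2N-\log^2m)\,M(\K),
\end{equation}
where the sum is over the boundary holes with time in $[m,N]$. For the second inequality, note that the boundary holes with time in $[n,n+1)$ contribute $O(c_0\log n/n)$ to the sum, and that $c_0$ is small. If $N-m=O(L)$, the same estimate gives $M(\K')\le4M(\K)$.

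Next, let $\K'$ be as above with $m\ge N/5$. Let $0\le\Phi\le2$ be $(N/10)^{-A}$-small for a family whose anchors lie in $\K'$ and whose positions lie in $[N/10,N]$. By \eqref{eq:compare}, Proposition \ref{prop:UI} applies to $\K'$ and to each of the $O(N)$ thin sets, with $\Gamma=N^{10}M(\K)$. Also $M(\K')\le N^{10}M(\K)$. Since $A$ is large in terms of $d$, we obtain
\begin{equation}\label{eq:small}
\int_Q\Phi\,W_{\K'}\,d\mu\le N^{-d-7}M(\K).
\end{equation}

\emph{Cusp holes.} The function $f_\nu$ is $t^{-2A}$-small, so \eqref{eq:small} with $\K'=\K$ suffices.

\emph{Auxiliary holes.} Let $\nu=\mc E_m$, so that $N\sim2m$. For each $i$, take the set $G_i$ of the family of interior holes of $\K$ with $k_i>m$ and $k_1,\dots,k_{i-1}\le m$. The complements of these sets are handled by Lemma \ref{lem:fibre}(ii) and \eqref{eq:small}. On their intersection we integrate in the directions $1,\dots,d$ by Lemma \ref{lem:fibre}(i). This gives at most $(2m)^de^{P(m)}\mu(\mc E_m)\le(2m)^de^{-\sqrt m}$, by \eqref{eq:aux}. This is negligible, because \eqref{eq:compare} with $\K'=\emptyset$ gives $M(\K)\ge\mu(Q)e^{-\log^2N}/9$.

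\emph{A decoupling inequality.} In the remaining cases, let $k_i\ge k_j$ be the two largest coordinates of $\bs k(\nu)$. Let $R\le\rho\le h_d$ and $\bs m=(k_i-\rho,k_j-\rho)$. Split $\K$ into four families $\mc P$, $\mc A_i$, $\mc A_j$, $\mc N$, according as a location exceeds $\bs m$ in neither coordinate, only in the $i$-th, only in the $j$-th, or in both. We claim that if $|Z|\le2$ and $Z$ is measurable for both $\F^i_{k_i+R}$ and $\F^j_{k_j+R}$, then
\begin{equation}\label{eq:decouple}
\int_QZ\,W_{\K\setminus\mc N}\,d\mu\le4N^4\int_Q\|Z\|^+_{\bs m}W_{\mc P}\,d\mu+4N^{-d-7}M(\K).
\end{equation}

Let $G_i$ be the set of Lemma \ref{lem:fibre} for the interior holes of $\mc A_i$ whose $i$-th coordinate exceeds $k_i+R$. Put $g_i=E^i_{k_i+R}(W_{\mc A_i}1_{G_i})$. This function is $\F^j_{k_j-\rho}$-measurable, and $0\le g_i\le2N^2$ by Lemma \ref{lem:fibre}(i) and (W1). Define $G_j$ and $g_j$ symmetrically. By \eqref{eq:small} for $\K'=\K\setminus\mc N$, inserting $1_{G_i\cap G_j}$ on the left of \eqref{eq:decouple} changes the integral by at most $4N^{-d-7}M(\K)$. The integral then becomes $\int_QW_{\mc P}E_{\bs m}(Zg_ig_j)\,d\mu$, which proves the claim. Note that $\mc P$ is admissible and contains all holes of $\K$ of time less than $N/5$.

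\emph{Interior holes.} Take $\rho=R$. Here $k_i+k_j=N$. Non-interior holes have their times delayed by $3R$, so $\mc N$ contains only interior holes, and it is as in Lemma \ref{lem:corner}. The anchors of $\mc N\cup\{\nu\}$ lie in $\mc P$. We have
$$M(\K\cup\{\nu\})-M(\K)=\int_Qu_\nu W_{\mc N}W_{\K\setminus\mc N}\,d\mu.$$
Apply \eqref{eq:decouple} to $Z=\pm u_\nu W_{\mc N}$, and then Lemma \ref{lem:corner} and \eqref{eq:small} with $\K'=\mc P$. This gives the bound $N^{-d-2}M(\K)$.

\emph{Boundary holes.} Take $\rho$ and $S'$ as in Lemma \ref{lem:boundary}. Then $i\in S'$. If $j\in S'$, let $I=\{i,j\}$ and keep $\mc N$ as above. If $j\notin S'$, let $I=\{i\}$ and let $\mc N$ instead consist of all holes of $\K$ with $k_i'>k_i-\rho$. In this second case $t=t_i+O(L)$, so $k_i=2N/3+O(L)$. A hole of $\mc N$ then has $k_i'=2N/3+O(L)$, and its other non-zero coordinates are $N/3+O(L)$.

In both cases $W_{\mc N}\le2$ by (W2), and all holes of $\mc N$ have time $N-O(L)$. Hence $M(\K\setminus\mc N)\le4M(\K)$. Moreover,
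$$\int_Q(f_\nu-C_1\gamma)W_{\K\setminus\mc N}\,d\mu\le N^{-d-2}M(\K).$$
For $I=\{i,j\}$ this follows from \eqref{eq:decouple}, Lemma \ref{lem:boundary} and \eqref{eq:small}, since the anchor of $\nu$ lies in $\mc P$. For $I=\{i\}$ it follows directly from Lemma \ref{lem:boundary} and \eqref{eq:small}, since $W_{\K\setminus\mc N}$ is $\F^i_{k_i-\rho}$-measurable and the anchor lies in $\K\setminus\mc N$. We conclude that
$$0\le M(\K)-M(\K\cup\{\nu\})\le2\int_Qf_\nu W_{\K\setminus\mc N}\,d\mu\le(8C_1\gamma+2N^{-d-2})M(\K)\le9C_1\gamma M(\K).\qedhere$$
\end{proof}

\appendix
\section{Lattice-Point Counting}\label{app}

Let $\phi,\phi'\ge0$ be Borel functions on $\R^{l+1}$. Siegel's formula \cite{Sie} states that the Haar mean of $\sum_{v\in\Lambda\setminus\{0\}}\phi(v)$ is $\int\phi$, and that it is $\zeta(l+1)^{-1}\int\phi$ if only primitive vectors are counted. For $l\ge2$, Rogers' formula \cite{Rog} states that the mean of $\sum\phi(v)\phi'(v')$ over linearly independent pairs $v,v'\in\Lambda$ is $\int\phi\int\phi'$. The map $\Lambda\mapsto\Lambda^*$ preserves the Haar measure.

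\begin{lem}\label{lem:pairs}
For an interior hole $\nu$ we have $\overline{F_\nu}\sim\textup{Vol}(\mc R)/(2\zeta(l+1))$ as $t\to\infty$. Let $\nu'\ne\nu$ be an interior hole with the same $S$ and with $t'\asymp t$, and let $g$ be the diagonal matrix with $\Lambda_{\bs t'}=g\Lambda_{\bs t}$. Then, for large $t$, the mean of $F_\nu\cdot(F_{\nu'}\circ g)$ is at most $t^{-1/4}\,\overline{F_\nu}$.
\end{lem}

\begin{proof}
The volumes $V,V'$ of the two regions are $t^{1-l+o(1)}$. The number of pairs $\pm v$ of primitive vectors in $\mc R$ has mean $V/(2\zeta(l+1))$ and second factorial moment $O(V^2)$. This gives the first claim.

If $\nu$ and $\nu'$ have the same type, they ask for primitive vectors in two disjoint symmetric regions. Such vectors are linearly independent, so the mean is at most $VV'$.

Otherwise, enlarge the regions to origin-symmetric boxes $\mc B,\mc B'$ of comparable volumes, and count the pairs of a primitive $v\in\Lambda\cap\mc B$ and a non-zero $v^*\in\Lambda^*\cap\mc B'$. We unfold the sum over $v$. The lattices containing a given primitive $v$ form an orbit of its stabiliser $\SL_l(\R)\ltimes\R^l$. For the invariant probability measure on this orbit, $\Lambda^*\cap v^\perp$ is a Haar-random lattice of covolume $\|v\|_2$. Each layer $\Lambda^*\cap\{v\cdot v^*=m\}$ with $m\in\Z\setminus\{0\}$ is a uniformly distributed translate of it. So the mean number of pairs is
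$$\frac{\textup{Vol}(\mc B')}{\zeta(l+1)}\int_{\mc B}\sum_{m\in\Z}\varphi_v(m)\,dv,$$
where $\varphi_v$ is the density of $v\cdot v^*$ for $v^*$ uniform in $\mc B'$.

This density is symmetric and unimodal, so $\sum_m\varphi_v(m)\le1+\varphi_v(0)$. If $\beta_i$ are the half-sides of $\mc B'$, then
$$\varphi_v(0)\le\min_i(|v_i|\beta_i)^{-1}\le\prod_i(|v_i|\beta_i)^{-1/(l+1)}.$$
Integrating over $\mc B$, we find that the mean is
$$\ll VV'\big(1+(VV')^{-1/(l+1)}\big)=V\,t^{-(l-1)^2/(l+1)+o(1)}.$$
Since $(l-1)^2/(l+1)\ge1/3$, the lemma follows.
\end{proof}

\end{document}
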